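\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\Sine}{\mathrm{Sine}_1}

\begin{document}
\title{On the Transition from Poisson to GOE Statistics in Random Matrices with Heavy-Tailed Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $n\times n$ real symmetric matrices with i.i.d.\ entries whose density is even, smooth and decays like $|x|^{-1-\alpha}$. For $1<\alpha<3$ we prove that the spectrum has a mobility edge at energies of order $n^{2/(1+\alpha)}$, between the bulk and the largest eigenvalues. Above this scale the local statistics are Poisson and a typical eigenvector lives on two coordinates. Below it the local statistics are those of the GOE, and we find the exponent that governs the number of coordinates occupied by a typical eigenvector. The two regimes are separated by an arbitrarily slowly growing factor.
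\end{abstract}

\section{Introduction and Formulation of Results.}

This paper determines how far into the spectrum of a heavy-tailed random matrix the Poisson statistics of the largest eigenvalues persist, and what replaces them. Let $H=(a_{ij})$ be an $n\times n$ real symmetric matrix whose entries $a_{ij}$, $i\le j$, are independent with a common density $f$. We assume that $f$ is even, positive and smooth, and that for some $1<\alpha<4$
\begin{equation}\label{dens}
\lim_{x\to\infty}x^{1+\alpha}f(x)\in(0,\infty),\qquad |f^{(j)}(x)|\le C_j(1+|x|)^{-1-\alpha-j},\quad j\ge0 .
\end{equation}
Symmetric stable laws and Student laws are examples. The matrix is not normalized. Its eigenvalues and unit eigenvectors are denoted by $\lambda_k$ and $u_k$, and we put $\beta=\min(\alpha,2)$.

Soshnikov and Fyodorov \cite{SF} computed averages of determinants for a rectangular matrix with Cauchy entries. Their answer is the one that a Poisson process of largest singular values would give. Soshnikov \cite{So} then proved the Poisson limit for Wigner matrices with $\alpha<2$, and Auffinger, Ben Arous and P\'ech\'e \cite{ABP} extended it to $\alpha<4$. These results concern the top of the spectrum, which is of order $n^{2/\alpha}$. There the eigenvalues follow the largest entries, and each eigenvector lives on two coordinates (see also \cite{BP}).

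The bulk of the spectrum has width $n^{1/\beta+o(1)}$. For $\alpha<2$ its study goes back to Cizeau and Bouchaud \cite{CB}, who predicted a localization transition; see \cite{BG,BoG} for the first rigorous results and \cite{TBT} for revised predictions. For $\alpha<1$ the transition takes place on the scale of the bulk and was analyzed by Aggarwal, Bordenave and Lopatto \cite{ABL}. For $\alpha>1$ it does not. Aggarwal, Lopatto and Yau \cite{ALY} proved GOE statistics at every energy $En^{1/\alpha}$ with fixed $E\neq0$ when $1<\alpha<2$, and Aggarwal \cite{Ag} proved bulk universality when $\alpha>2$. So for $\alpha>1$ the statistics have to change somewhere between $n^{1/\beta}$ and $n^{2/\alpha}$. To our knowledge, the location of the change and the local statistics at these intermediate energies were not known.

Fix $\varepsilon>0$ and let $\lambda=\lambda(n)$ be an energy with
\begin{equation}\label{range}
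n^{1/\beta+\varepsilon}\le\lambda=o(n^{2/\alpha}).
\end{equation}
The results depend on one parameter,
\[
\tau=n^2f(\lambda)\asymp\big(n^{2/(1+\alpha)}/\lambda\big)^{1+\alpha},
\]
which turns out to be the density of eigenvalues at $\lambda$. Let $\Xi_n=\sum_k\delta_{\tau(\lambda_k-\lambda)}$. We write $\Sine$ for the bulk scaling limit of the GOE with unit density. Point processes converge in distribution with respect to the vague topology.

\begin{theorem}
Assume (\ref{dens}) and (\ref{range}).

(i) If $\lambda/n^{2/(1+\alpha)}\to\infty$, that is $\tau\to0$, then $\Xi_n$ converges to the Poisson point process of intensity one.

(ii) If $\lambda/n^{2/(1+\alpha)}\to0$, that is $\tau\to\infty$, then $\Xi_n$ converges to $\Sine$.
\end{theorem}

Both cases occur exactly when $1<\alpha<3$. For $3\le\alpha<4$ the whole range (\ref{range}) is Poisson. The number of eigenvalues in $[\lambda,2\lambda]$ is of order $\tau\lambda$, so the transition occurs at eigenvalues whose rank, as well as size, is of order $n^{2/(1+\alpha)}$.

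To describe the eigenvectors, choose $k$ uniformly among the indices with $\lambda_k\in[\lambda,2\lambda]$. Then choose a coordinate $J$, equal to $j$ with probability $u_k(j)^2$, and put
\[
Y=u_k(J)^{-2}.
\]
If $u_k$ is spread evenly over some set of coordinates, $Y$ is the size of that set.

\begin{theorem}
Assume (\ref{dens}) and (\ref{range}).

(i) If $\tau\to0$, then $Y\to2$ in probability.

(ii) If $\tau$ is bounded, then $Y$ is bounded in probability.

(iii) If $\tau\to\infty$, then $\log Y/\log\tau\to\beta/(\beta-1)$ in probability.
\end{theorem}

Thus typical eigenvectors are completely localized if and only if $\lambda\gtrsim n^{2/(1+\alpha)}$. At an energy $\lambda=n^{e}$ below the mobility edge they occupy $n^{d+o(1)}$ coordinates, where $d=\beta(2-(1+\alpha)e)/(\beta-1)$. For $\alpha<2$ this dimension takes every value in $(0,1)$ between the mobility edge and the bulk.

Here is the heuristic reason for the threshold. Each large entry creates a state on two coordinates. Near $\lambda$ the energies of these states have spacing $1/\tau$, and any two states are coupled by entries of order one. This resembles the Rosenzweig--Porter model, whose extended non-ergodic phase was predicted in \cite{KKCA} and established in \cite{SW}. For heavy-tailed couplings an exponent equivalent to $\alpha/(\alpha-1)$ was predicted by Biroli and Tarzia \cite{BT}. A direct comparison of eigenvalues with entries does not reach the threshold, because the rest of the matrix shifts each level by a random amount much larger than the spacing. Both theorems rest instead on the following proposition and on a formula obtained in its proof.

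\begin{proposition}
Assume (\ref{dens}) and (\ref{range}). Let the $n\times n$ symmetric matrix $H$ have independent entries with even densities $f_{ij}$ such that $|f_{ij}(x)/f(x)-1|\le(2+2|x|)^{-1}$. For an interval $I\subset[\lambda/2,3\lambda]$, let $N(I)$ be the number of eigenvalues in $I$ and $\nu=n^2\int_If$. Then for some $c,C>0$, uniformly in $I$,
\[
\EE N(I)=\nu+O\big(n^{-c}(1+\nu)\big),\qquad \Var N(I)\le C(1+\nu)+n^{-c}\nu^2 .
\]
\end{proposition}

Several ideas come from earlier work. Dilating the random variables to obtain a Wegner estimate is the device of Hislop and Klopp \cite{HK}. Moments of $N(I)$ are bounded as in Combes, Germinet and Klein \cite{CGK}. Fractional moments of the resolvent were introduced in \cite{AM} and used for heavy tails in \cite{BoG}. The reverse heat flow is from \cite{EPRSY}. The one deep result we use is the theorem of Landon, Sosoe and Yau \cite{LSY} on Dyson Brownian motion.

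Proposition 1 is proved in Section 2. Section 3 contains a fractional moment bound (Proposition 2) and the proofs of Theorems 1.1(i) and 1.2. Theorem 1.1(ii) is proved in Section 4. Two lemmas on Gaussian matrices, and the statement we need from \cite{LSY}, are in the Appendix.

\section{Proof of Proposition 1}

Fix $s\in(1,\beta)$ with $s(1/\beta+\varepsilon)>1$; every $s$ close to $\beta$ will do. Below $n$ is large, and the constants $c,C>0$ may change from line to line. By (\ref{range}),
\begin{equation}\label{basic}
n\lambda^{-s}\le n^{-c},\qquad \tau\le n^{1-c}/\lambda,\qquad \tau\lambda\to\infty .
\end{equation}
Call a matrix \emph{admissible} if its entries are as in Proposition 1 and its size is at most $n$. The numbers $\lambda$ and $\tau$ always refer to $n$. We write $G(z)=(H-z)^{-1}$ and $|G|=(G^*G)^{1/2}$.

Let $h,\tilde h$ be independent vectors with independent coordinates whose densities are as in Proposition 1. Average over the signs of the coordinates, and use the concavity and subadditivity of $x^{s/2}$. For $Q\ge0$ and any complex matrix $T$ this gives
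\begin{equation}\label{signs}
\EE(h^tQh)^{s/2}\le C\sum_lQ_{ll}^{s/2},\qquad \EE|h^tT\tilde h|^s\le C\sum_{l,m}|T_{lm}|^s .
\end{equation}

Let $S^\theta$ be obtained from $H$ by replacing the entries with $|a_{ij}|>\theta$ by zero. Let $\|\cdot\|_{s\to s}$ be the operator norm on $\ell^s$. It dominates the spectral radius, and hence the usual norm of a symmetric matrix.

\begin{lemma}
Let $H$ be admissible, $D>0$ and $1\le\theta\le\lambda$. There is $\delta=\delta(D)>0$ such that with probability at least $1-n^{-D}$
\[
\|S^\theta\|_{s\to s}\le(n^{1/s}+\theta)\log^3n,\qquad \|S^{\delta\lambda}\|_{s\to s}\le\lambda/8 .
\]
\end{lemma}

{\bf Proof.} Write $S^\theta$ as a sum of $O(\log n)$ matrices $S_b$, $b=1,2,4,\dots$. Here $S_1$ holds the entries of modulus at most $1$, and the other $S_b$ hold those of modulus in $(b/2,b]$. An entry of $S_b$ is nonzero with probability at most $Cb^{-s}$. Put $d=1+nb^{-s}$. By the Chernoff bound and the matrix Bernstein inequality \cite{Tr}, outside an event of probability $n^{-D-2}$,
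\[
\|S_b\|_{1\to1}\le Cbd\log n,\qquad \|S_b\|_{2\to2}\le Cb\sqrt d\log n .
\]
The Riesz--Thorin theorem gives $\|S_b\|_{s\to s}\le Cbd^{1/s}\log n\le C(b+n^{1/s})\log n$, and the first bound follows.

Now take $\theta=\lambda n^{-\kappa}$ with $\kappa>0$ so small that $n\theta^{-s}\le n^{-c}$. For a large constant $K$, with probability at least $1-n^{-D-1}$ no row has more than $K$ entries of modulus above $\theta$. Then $\|S^{\delta\lambda}\|_{s\to s}\le o(\lambda)+K\delta\lambda$, and we choose $\delta=1/(10K)$. $\Box$

\medskip
We next vary one entry. Fix $i<j$ and all entries except $a=a_{ij}$. Let $H'$ be the minor without the indices $i,j$, and $G'$ its resolvent. Let $h_1,h_2$ be the rows $i,j$ of $H$ with the coordinates $i,j$ removed. Put
\[
B(z)=z-\operatorname{diag}(a_{ii},a_{jj})+\big(h_p^tG'(z)h_q\big)_{p,q=1,2},\qquad \sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
By the Schur formula, the $\{i,j\}$ block of $G(z)$ is $(a\sigma-B(z))^{-1}$, and
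\begin{equation}\label{det}
\det(H-z)=\det(H'-z)\det(a\sigma-B(z)).
\end{equation}
So a real $E\notin\spec H'$ is an eigenvalue of $H$ exactly when $a$ is one of
\[
a_\pm(E)=B_{12}(E)\pm\sqrt{B_{11}(E)B_{22}(E)} .
\]
Except for finitely many $E$, the two roots are distinct and the eigenvalue is simple.

Define $w_{ij}(k)=2a_{ij}u_k(i)u_k(j)/\lambda_k$ for $i<j$, and $w_{ii}(k)=a_{ii}u_k(i)^2/\lambda_k$. Then
\begin{equation}\label{euler}
\sum_{i\le j,\ |a_{ij}|>\theta}w_{ij}(k)=1-u_k^tS^\theta u_k/\lambda_k .
\end{equation}
The ordered eigenvalues are Lipschitz functions of $a$, and almost surely $w_{ij}(k)=(a/\lambda_k)\,\partial\lambda_k/\partial a$. Change variables from $a$ to $E=\lambda_k(a)$ by the area formula. For $I\subset(0,\infty)$ and $\Phi\ge0$ we obtain
\begin{equation}\label{area}
\EE_a\sum_{\lambda_k\in I}|w_{ij}(k)|\,\Phi(a,\lambda_k)=\int_I\sum_\pm\frac{|a_\pm|}{E}f_{ij}(a_\pm)\,\Phi(a_\pm,E)\,dE ,
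\end{equation}
where only real roots are counted. For $i=j$ the same formula holds with a single root.

\begin{lemma}
Let $H$ be admissible. For an integer $p\ge1$ and an interval $I\subset[\lambda/4,4\lambda]$,
\begin{equation}\label{crude}
\EE N(I)^p\le C_p\big(\tau|I|+(\tau|I|)^p\big)+1/n .
\end{equation}
For $E\in[\lambda/2,3\lambda]$, $0<y\le1$ and any fixed $D$,
\begin{gather}
\PP\big(\dist(E,\spec H)\le y/\tau\big)\le Cy+1/n,\qquad \EE\big(\Tr|G(E+i/\tau)|^2\big)^2\le C(1+\tau^4),\label{near}\\
\PP\big(\Tr|G(E+i/\tau)|>5n/\lambda\big)\le n^{-D},\qquad \PP\big(\Tr|G(E)|>5n/\lambda\big)\le n^{-c}.\label{trace}
\end{gather}
\end{lemma}

{\bf Proof.} Take $\delta=\delta(p+1)$ from Lemma 1. If $\|S^{\delta\lambda}\|\le\lambda/8$, then by (\ref{euler})
\[
N(I)\le2\sum_{i\le j}\sum_{\lambda_k\in I}|w_{ij}(k)|\,1_{|a_{ij}|>\delta\lambda}.
\]
By (\ref{area}), the average over $a_{ij}$ of the $(i,j)$ term is at most $C\lambda^{-1-\alpha}|I|$. The counting function $N'$ of the minor does not depend on $a_{ij}$, and by interlacing $N(I)\le N'(I)+2\le N(I)+4$. Therefore
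\[
\EE N(I)^p\le C\tau|I|\,\EE(N(I)+4)^{p-1}+1/n .
\]
Induction on $p$ gives (\ref{crude}), which contains the first bound in (\ref{near}).

Eigenvalues outside $[\lambda/4,4\lambda]$ contribute at most $4n/\lambda$ to $\Tr|G|$ and at most $16n/\lambda^2\le1$ to $\Tr|G|^2$. Group the other eigenvalues dyadically by their distance from $E$. By (\ref{crude}), their contributions at $E+i/\tau$ have $L^p$ norms at most $C_p\tau\log n$ and $C_p\tau^2$ respectively. At the real point $E$ the first contribution grows by a factor of at most $1+(\tau\dist(E,\spec H))^{-1}$. The remaining bounds now follow from (\ref{basic}) and Markov's inequality. $\Box$

\medskip
We can now prove the proposition. For a small $c_1>0$, let $\cG_{ij}(E)$ be the event that $E\notin\spec H'$, that $\|B(E)-E\|\le n^{-c_1}\lambda$, and that all entries of the rows $i,j$ other than $a_{ij}=a_{ji}$ have modulus at most $\lambda/8$. This event does not depend on $a_{ij}$. If $\Tr|G'(E)|\le5n/\lambda$, then (\ref{signs}) and Jensen's inequality give
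\[
\EE\big[(h_p^t|G'(E)|h_p/\lambda)^{s/2}\,\big|\,H'\big]\le Cn\lambda^{-s}.
\]
Also $|h_p^tG'h_q|^2\le(h_p^t|G'|h_p)(h_q^t|G'|h_q)$. By (\ref{basic}) and (\ref{trace}) we can therefore fix $c_1$ so that $\PP(\cG_{ij}(E))\ge1-n^{-c_1}$ for all $E\in[\lambda/2,3\lambda]$. On $\cG_{ij}(E)$,
\begin{equation}\label{roots}
a_\pm=\pm E\,(1+O(n^{-c})),\qquad \sum_\pm\frac{|a_\pm|}Ef_{ij}(a_\pm)=2f(E)(1+O(n^{-c})).
\end{equation}
On the same event $a_\pm\sigma-B(E)$ has a unit null vector $v=(1,\pm1)/\sqrt2+O(n^{-c})$. The corresponding eigenvector of $H$ is proportional to
\begin{equation}\label{vector}
\big(v,\,-G'(E)h\big),\qquad h=v_1h_1+v_2h_2 .
\end{equation}
In particular, $\hat w_{ij}(k)=w_{ij}(k)1_{\cG_{ij}(\lambda_k)}$ is nonnegative. Put $p_k=\sum_{i<j}\hat w_{ij}(k)$.

Take $\theta=\lambda n^{-c_1/8}$. For $\lambda_k\in I$, (\ref{euler}) bounds $|1-p_k|$ by $2\|S^\theta\|/\lambda$ plus the sum of $|w_{ij}(k)|1_{|a_{ij}|>\theta}$ over the diagonal and over the pairs where $\cG_{ij}(\lambda_k)$ fails. We estimate the first term by Lemmas 1 and 2. For the second we use (\ref{area}) and the bound $|a|f_{ij}(a)/E\le Cn^{c_1/2}f(\lambda)$, valid for $|a|>\theta$. The result is
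\begin{equation}\label{unity}
\EE\sum_{\lambda_k\in I}|1-p_k|\le n^{-c}(1+\nu).
\end{equation}

Let $\hat N=\sum_{\lambda_k\in I}p_k$. By (\ref{area}) and (\ref{roots}), $\EE\hat N=\nu(1+O(n^{-c}))$, and (\ref{unity}) gives the formula for $\EE N(I)$. Using interlacing as in Lemma 2, we also get
\[
\EE\,N(I)\hat N\le(1+n^{-c})\,\nu\,(\EE N(I)+4).
\]
For any fixed $c'>0$, (\ref{crude}) shows that $N(I)\le n^{c'}(1+\nu)$ with probability at least $1-n^{-3}$. Since $N(I)-\hat N\le n$, (\ref{unity}) yields $\EE\,N(I)(N(I)-\hat N)\le n^{-c}(1+\nu)^2$. Adding the last two bounds gives the variance estimate. This completes the proof of Proposition 1.

\medskip
We record the formula mentioned in the Introduction. Let $f_{ij}=f$. On $\cG(E)=\cG_{12}(E)$, define $H^E$ by replacing $a_{12}$ with $a_+(E)$ or $a_-(E)$, according to an independent fair coin. Let $\Phi(H,E)\ge0$ be bounded, and let $\Phi_{ij}$ be the same function with the indices $i,j$ in the roles of $1,2$. By (\ref{area}) and (\ref{roots}),
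\begin{equation}\label{palm}
\EE\sum_{\lambda_k\in I}\sum_{i<j}\hat w_{ij}(k)\Phi_{ij}(H,\lambda_k)=\int_In^2f(E)\Big(\EE\big[\Phi(H^E,E);\cG(E)\big]+O(n^{-c})\Big)dE .
\end{equation}

\begin{corollary}
Let $H$ be as in Proposition 1, $\tau\to\infty$ and $E=\lambda+o(\lambda)$. For each fixed $z$ with $\Im z>0$,
\[
\tau^{-1}\Tr G(E+z)-\tau^{-1}\EE\Re\Tr G(E+i)\to i\pi\quad\text{in }L^1 .
\]
\end{corollary}

{\bf Proof.} Let $\mu=\tau^{-1}\sum_k\delta_{\lambda_k-E}$. By Proposition 1, $\mu(I)\to|I|$ in $L^2$ for each bounded interval $I$. By (\ref{crude}), $\EE\int_{|x|>R}x^{-2}d\mu\le C/R+o(1)$. Hence, in $L^1$,
\[
\int\big((x-z)^{-1}-(x-i)^{-1}\big)d\mu\to0,\qquad \int\Im(x-i)^{-1}d\mu\to\pi .
\]
It remains to show that the variance of $\int x(1+x^2)^{-1}d\mu$ tends to zero. With a smooth cutoff, write the integrand as $\phi_1+\phi_2$, where $\phi_1$ is supported in $[-\lambda/4,\lambda/4]$, $|\phi_1'|\le C/(1+x^2)$, and $\phi_2$ has total variation $O(1/\lambda)$. Integrate by parts and use Proposition 1. The standard deviation of $\int\phi_1d\mu$ is at most
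\[
\frac C\tau\int_{-\lambda/4}^{\lambda/4}\frac{\sqrt{1+\tau|x|}+n^{-c}\tau|x|}{1+x^2}\,dx\to0 .
\]
By interlacing, changing one row and column of $H$ changes $\int\phi_2d\mu$ by $O(1/(\tau\lambda))$. So its variance is $O(n/(\tau\lambda)^2)=o(1)$. $\Box$

\section{Proofs of Theorems 1.1(i) and 1.2}

In this section $f_{ij}=f$. The vectors $e_i$ are the standard basis and $|\cdot|$ is the Euclidean norm.

\begin{proposition}
There are $c_*,C>0$ with the following property. Let $E\in[\lambda/2,3\lambda]$, $\max(1,1/\tau)\le\eta\le\lambda$ and $\tau\eta^{1-s}\le c_*$. Then for a matrix $H$ of any size $m\le n$,
\[
\EE\sum_i|G(E+i\eta)e_i|^s\le C\big(n\lambda^{-s}+\tau\eta^{1-s}\big).
\]
\end{proposition}

{\bf Proof of Proposition 2.} Put $z=E+i\eta$, $g_i=|Ge_i|$, $\cX=\sum_ig_i^s$ and $X_m=\EE\cX$. Take $\delta=\delta(4)$ from Lemma 1, $S=S^{\delta\lambda}$ and $r_i=|\sum_jS_{ij}Ge_j|$. Take the inner product of the identity $zGe_i+e_i=\sum_ja_{ij}Ge_j$ with $Ge_i$. Since $(G^*G)_{ij}=\Im G_{ij}/\eta$,
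\[
|z|g_i^2\le g_i(1+r_i)+A_i,\qquad A_i=\eta^{-1}\sum_{j:\,|a_{ij}|>\delta\lambda}|a_{ij}||\Im G_{ij}| .
\]
Thus $g_i\le(1+r_i)/|z|+(A_i/|z|)^{1/2}$.

We also have $\sum_ir_i^s\le\|S\|_{s\to s}^s\,\cX$. To see this, pair the vectors $Ge_j\in\mathbb R^{2m}$ with a standard Gaussian vector, apply $S$ to the resulting scalars, and average the $s$-th powers. So on the event $\|S\|_{s\to s}\le\lambda/8$ the terms $r_i$ can be absorbed in the left side. On the complement we use $\cX\le n$. This gives
\begin{equation}\label{rec}
X_m\le Cn\lambda^{-s}+C\sum_{i,j}\EE\Big[\Big(\frac{|a_{ij}||\Im G_{ij}|}{\lambda\eta}\Big)^{s/2};\ |a_{ij}|>\delta\lambda\Big].
\end{equation}
Because $|G_{ij}|\le1$, the diagonal terms add up to $O(n\lambda^{-\alpha})$. For the same reason and by (\ref{trace}), in an off-diagonal term we may assume $\Tr|G'(z)|\le5n/\lambda$.

Let $B=B(z)$, $x=a_{ij}-B_{12}$ and $b=B_{11}B_{22}$, so that $G_{ij}=x/(x^2-b)$. Put $d=\min_\pm|x\pm\sqrt b|$ and $\rho=\max(|x|,|b|^{1/2})$. Then $|x^2-b|\ge d\rho$, and
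\[
\big|\Im\big(x(\bar x^2-\bar b)\big)\big|\le2\rho^2|\Im x|+\rho|\Im b| .
\]
If $|a_{ij}|>\delta\lambda$, then $\rho\ge\delta\lambda/2$ unless $|B_{12}|>\delta\lambda/2$. In all cases $\rho\ge|\Im b|^{1/2}$. Consequently
\[
|\Im G_{ij}|\le\min\Big(\frac1d,\frac{\omega}{d^2}\Big),\qquad \omega=2|\Im B_{12}|+\frac{2|\Im b|}{\delta\lambda}+|\Im b|^{1/2}1_{|B_{12}|>\delta\lambda/2},
\]
and $\omega$ does not depend on $a_{ij}$. Put $q=1-s/2<1/2$. Since $1<s<2$, the integral over $a_{ij}$ of $\min(1/d,\omega/d^2)^{s/2}$ is at most $C\omega^q$. So the average over $a_{ij}$ of the term in (\ref{rec}) is at most $C\lambda^{-1-\alpha}\eta^{-s/2}\omega^q$.

Let $\EE'$ and $\PP'$ be conditional on $H'$, and $\cX'=\sum_l|G'e_l|^s$. We have $\Im B_{pp}=\eta(1+|G'h_p|^2)$ and $|\Im B_{12}|\le\eta|G'h_1||G'h_2|$. From (\ref{signs}), H\"older's inequality and $n\le\lambda^s$,
\[
\EE'|G'h_p|^s\le C\cX',\qquad \EE'|B_{pp}|^{s/2}\le C\lambda^{s/2},\qquad \EE'|B_{12}|^s\le Cn^q\cX' .
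\]
The last bound implies $\PP'(|B_{12}|>\delta\lambda/2)\le C\lambda^{-s^2/2}\cX'\le C\lambda^{-q}\cX'$. Given $H'$, the entries $B_{11}$ and $B_{22}$ are independent, and $|\Im b|\le|B_{11}|\Im B_{22}+|B_{22}|\Im B_{11}$. As $2q\le s$, we obtain
\[
\EE'|\Im B_{12}|^q\le C\eta^q(1+\cX'),\qquad \EE'|\Im b|^q\le C(\eta\lambda)^q(1+\cX').
\]
Apply the Cauchy--Schwarz inequality to the last term of $\omega$ and recall that $\eta\ge1$. Altogether $\EE'\omega^q\le C\eta^q(1+\cX')$, and (\ref{rec}) becomes
\[
X_m\le Cn\lambda^{-s}+C\tau\eta^{1-s}(1+X_{m-2}),\qquad X_0=X_{-1}=0 .
\]
If $Cc_*\le1/2$, the proposition follows by induction on $m$. $\Box$

\medskip
By (\ref{signs}), under the conditions of Proposition 2 we also have
\begin{equation}\label{Gh}
\EE|G'(E+i\eta)h_p|^s\le C\big(n\lambda^{-s}+\tau\eta^{1-s}\big),\qquad p=1,2 .
\end{equation}

{\bf Proof of Theorem 1.1(i).} Fix $y\in\mathbb R$ and $\zeta$ with $\Im\zeta>0$. Put $E=\lambda+y/\tau$, $z=\lambda+\zeta/\tau$ and $(i,j)=(1,2)$. Limits of random quantities are in probability. By (\ref{Gh}) with $\eta=1/\tau$, $|G'(\lambda+i/\tau)h_p|\to0$. The spectral theorem then gives $|G'(z)h_p|\to0$. Together with (\ref{near}) it also gives $|G'(E)h_p|\to0$. Hence
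\[
\partial_zB(z)=1+o(1),\qquad B(z)-B(E)=(z-E)(1+o(1)).
\]
Differentiating the logarithm of (\ref{det}), we find
\[
\tau^{-1}\big(\Tr G(z)-\Tr G'(z)\big)=\Tr\Big[\big(\tau(a\sigma-B(E))-(\zeta-y)(1+o(1))\big)^{-1}(1+o(1))\Big].
\]
For $H$, both eigenvalues of $a\sigma-B(E)$ are $-\lambda(1+o(1))$, so the right side tends to $0$. For $H^E$ they are $0$ and $-2\lambda(1+o(1))$, so it tends to $1/(y-\zeta)$.

Let $\Xi_n^E$ be the process $\Xi_n$ built from $H^E$. Let $\Delta$ be the distribution function of the signed measure $\Xi_n^E-\Xi_n-\delta_y$. Interlacing gives $|\Delta|\le3$, and we have shown that $\int\Delta(\xi)(\xi-\zeta)^{-2}d\xi\to0$ for all non-real $\zeta$. A bounded function orthogonal to all the functions $(\xi-\zeta)^{-2}$ has a constant Poisson integral. By the Hahn--Banach theorem, their span is dense among the $L^1$ functions with zero integral. So for smooth compactly supported $\phi\ge0$ we have $\int\Delta\phi'\to0$, that is,
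\[
\Xi_n^E(\phi)-\Xi_n(\phi)\to\phi(y).
\]

Put $\Lambda_n(r)=\EE e^{-r\Xi_n(\phi)}$. By (\ref{unity}), (\ref{palm}) and dominated convergence in $y$, uniformly in $r\in[0,1]$,
\[
-\Lambda_n'(r)=\EE\sum_k\phi(\tau(\lambda_k-\lambda))e^{-r\Xi_n(\phi)}=\Lambda_n(r)\int\phi(y)e^{-r\phi(y)}dy+o(1).
\]
Therefore $\Lambda_n(1)\to\exp(-\int(1-e^{-\phi}))$, which is the Laplace functional of the Poisson process. $\Box$

\medskip
{\bf Proof of Theorem 1.2.} Let $I=[\lambda,2\lambda]$. Now let $E$ be a random point of $I$, independent of $H$, with density proportional to $f$. This density is comparable to the uniform one. In the notation of (\ref{vector}), put $\gamma=|G'(E)h|^2$. Up to factors $1+O(n^{-c})$, the normalized eigenvector (\ref{vector}) satisfies
\[
u(i)^2=u(j)^2=\frac1{2+2\gamma},\qquad w_{ij}=u(i)^2+u(j)^2 .
\]
For a given $k$, the pairs $\{i,j\}$ for which $\cG_{ij}(\lambda_k)$ holds are disjoint, because $a_{ij}$ is then the only entry of these rows with modulus above $\lambda/8$. Also $N(I)/\nu\to1$ in $L^1$. So (\ref{palm}) gives, uniformly in $0\le y_1\le y_2\le\infty$,
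\begin{equation}\label{Ygamma}
\PP\big((1-n^{-c})y_1\le Y\le(1+n^{-c})y_2\big)\ge\PP\big(\cG(E),\ y_1\le2+2\gamma\le y_2\big)-o(1).
\end{equation}
It remains to estimate $\gamma$.

For the upper bound take $\eta=C_*\max(1/\tau,\tau^{1/(s-1)})$ with a large constant $C_*$. This choice is allowed in Proposition 2, since $\tau\lambda^{1-s}\le C(n\lambda^{-s})^2\to0$. Divide $I$ into intervals with lengths between $\eta/2$ and $\eta$. If $I_0$ is one of them and $E_0$ is its left endpoint, then for all real $\mu$ and $0<y\le1$
\[
\frac1{|I_0|}\int_{I_0}\frac{1_{|\mu-E|>y/\tau}}{(\mu-E)^2}\,dE\le\frac{C\tau\eta}{y\,|\mu-E_0-i\eta|^2}.
\]
Integrate this against the spectral measures of $H'$ in the vectors $h_1$ and $h_2$. By (\ref{near}), (\ref{Gh}) and Markov's inequality, the ratio of $\gamma$ to
\[
\tau\eta\,\big(n\lambda^{-s}+\tau\eta^{1-s}\big)^{2/s}
\]
is bounded in probability. This quantity tends to zero if $\tau\to0$, is bounded if $\tau$ is bounded, and is $O(\tau^{s/(s-1)})$ if $\tau\to\infty$. We have proved (i) and (ii). Since $s$ can be arbitrarily close to $\beta$, we have also proved the upper bound in (iii).

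For the lower bound, suppose that some $\kappa\ge0$ has the property that $\PP(Y\ge\tau^\kappa)\to1$ whenever (\ref{range}) holds and $\tau\to\infty$. This is trivially true for $\kappa=0$. Call a unit vector $u$ \emph{spread} if its coordinates with $u(l)^2\le2\tau^{-\kappa}$ carry at least half of its mass. Then
\[
\|u\|_\beta^2\ge c\,\tau^{\kappa(2-\beta)/\beta}.
\]
Apply the assumed property to $H'$. In probability, only $o(\tau\lambda)$ eigenvalues of $H'$ in $I$ have an eigenvector that is not spread. So for fixed $y$, with probability tending to one none of these lies within $y/\tau$ of $E$. On the other hand, by Proposition 1 and interlacing, $H'$ has an eigenvalue within $y/\tau$ of $E$ with probability at least $1-C/y-o(1)$. With such a probability, therefore, there is a spread eigenvector $u$ of $H'$, determined by $H'$ and $E$, for which
\[
\gamma\ge(\tau/y)^2(h\cdot u)^2 .
\]

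By (\ref{dens}), the characteristic function $\chi$ of $f$ satisfies $1-\chi(\xi)\ge c|\xi|^\beta$ near zero and $\chi(\xi)=O(\xi^{-2})$ at infinity. Hence $|\chi(\xi)|\le(1+c|\xi|^\beta)^{-1}$ for all $\xi$. Given $u$, the characteristic function of $(h_1\pm h_2)\cdot u/\|u\|_\beta$ obeys the same bound. As $\beta>1$, this variable has a uniformly bounded density. Next, (\ref{signs}) holds with any exponent $s'\in(1,\beta)$ and gives
\[
\EE'|h_p\cdot u|^{s'}\le Cn^{1-s'/\beta}\|u\|_\beta^{s'} .
\]
Taking $s'$ close to $\beta$, we see that the error $O(n^{-c})$ in $v$ changes $h\cdot u$ by $o(\|u\|_\beta)$ in probability. So $\|u\|_\beta/|h\cdot u|$ is bounded in probability.

By (\ref{Ygamma}), the assumed property now holds for every exponent smaller than $2+\kappa(2-\beta)/\beta$. The map $\kappa\mapsto2+\kappa(2-\beta)/\beta$ is a contraction with fixed point $\beta/(\beta-1)$. Iterating it proves (iii). $\Box$

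\section{Proof of Theorem 1.1(ii)}

Let $\tau\to\infty$ and $t=1/\tau$. We first add a Gaussian component to $H$. We then construct an auxiliary matrix, of size comparable to $\tau$, whose local statistics are $\Sine$ with density slightly below one. Its counting function is dominated by the one we want to study, and Proposition 1 forces the two to be close.

Below $W$ is a GOE matrix with variance $1$ off the diagonal and $2$ on it.

\medskip
{\bf Step 1. A Gaussian component.} Let $P_r$ be convolution with $N(0,r)$, and put $f_r=\sum_{j=0}^8(-r/2)^jf^{(2j)}/j!$. For small $r$ this is a probability density. Differentiating $P_rf_r$ in $r$ gives
\[
P_tf_t-f=\psi^{(4)},\qquad \psi=\frac1{2\cdot8!}\int_0^t(r/2)^8P_rf^{(14)}dr,\qquad |\psi|\le Ct^9f .
\]
Let $V$ be a symmetric matrix, independent of $W$, whose entries are independent with density $f_t$ off the diagonal and $f_{2t}$ on it. Put $\tilde H=V+\sqrt t\,W$. By (\ref{dens}), $V$ and $\tilde H$ are admissible. So are the matrices obtained by interpolating linearly between the entry densities of $H$ and $\tilde H$.

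Let $\phi$ be a real linear combination of functions $\Im(\xi-\zeta_l)^{-1}$ with $\Im\zeta_l>0$, and put $\Theta=e^{i\Xi_n(\phi)}$. Integrate by parts four times in each entry. The derivative of $\EE\Theta$ along the interpolation is then bounded by
\[
Ct^9\sum_{i\le j}\EE|\partial^4\Theta/\partial a_{ij}^4| .
\]
Here $\partial^4\Theta/\partial a_{ij}^4$ is $\Theta$ times a bounded linear combination of products of four matrix entries. The matrices involved are $G(\lambda+\zeta_l/\tau)$, their squares, and the complex conjugates of these. With $\mathcal T=\Tr|G(\lambda+i/\tau)|^2$, each of them has norm at most $C\tau^2$ and squared Hilbert--Schmidt norm at most $C\tau^2\mathcal T$. Each product either has two $(i,i)$ entries and two $(j,j)$ entries, or has at least two $(i,j)$ entries. The sum over $i,j$ is therefore at most $C(\tau^4\mathcal T^2+\tau^6\mathcal T)$. By (\ref{near}) its expectation is $O(\tau^8)$. So the values of $\EE\Theta$ for $H$ and $\tilde H$ differ by $O(1/\tau)$.

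By (\ref{crude}), $\EE\int(1+\xi^2)^{-1}d\Xi_n\le C$ for both matrices. The functions $\phi$ used above approximate every continuous compactly supported function in the norm $\sup(1+\xi^2)|\phi(\xi)|$. (After a Cayley transform, this is the density of the span of the Poisson kernels of the disc.) It is thus enough to prove the theorem for $\tilde H$.

\medskip
{\bf Step 2. Conditioning on $V$.} Put $b_n=t\,\EE\Re\Tr(\tilde H-\lambda-i)^{-1}$. By (\ref{trace}), $b_n=o(\lambda)$. Let $v_j$ be the eigenvalues of $V-\lambda-b_n$. In an eigenbasis of $V$, the matrix $\tilde H-\lambda$ becomes
\[
M=\operatorname{diag}(v_j)+b_n+\sqrt t\,W,
\]
where $W$ is again a GOE matrix independent of $V$. Apply Corollary 1 to $\tilde H$ at $\lambda$ and to $V$ at $\lambda+b_n$. By Vitali's theorem, every subsequence has a further subsequence along which, almost surely in $V$,
\begin{equation}\label{cond}
t\,\EE_W\Tr(M-z)^{-1}-b_n\to i\pi,\qquad t\sum_j\Im\frac1{v_j-z}\to\pi\qquad\text{for all }\Im z>0 .
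\end{equation}
The second relation says that $t\sum_j(1+v_j^2)^{-1}\delta_{v_j}$ converges weakly to $(1+v^2)^{-1}dv$. In Steps 3 and 4 the $v_j$ are deterministic and satisfy (\ref{cond}).

Fix $R\ge1$. Let $\Pi$ be the projection on the coordinates with $|v_j|\le R$, and $L$ its rank. Then $tL\to2R$. Let $M_{\rm in}$ and $M_{\rm out}$ be the diagonal blocks of $M$ on the range and on the kernel of $\Pi$. Let $\mu_k$ be the eigenvalues of $M_{\rm out}$. The Schur complement of $M_{\rm out}-z$ in $M-z$ is
\[
F(z)=M_{\rm in}-z-t\sum_k\frac{x_kx_k^t}{\mu_k-z},
\]
where the $x_k$ are independent standard Gaussian vectors in $\mathbb R^L$, independent of both diagonal blocks. Let $U$ be independent and uniform on $[0,\tau^{-2}]$. Our auxiliary matrix is the real symmetric matrix $F=F(U)$.

\medskip
{\bf Step 3. The density of states of $F$.} Put $\ell(w)=\int_{-R}^R(v-w)^{-1}dv$. Then
\[
\ell(i\pi)=i\pi\rho_R,\qquad \rho_R=\frac2\pi\arctan\frac R\pi .
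\]
We claim that there is $C$ such that for every $\eta\in(0,1]$
\begin{equation}\label{dos}
\PP\big(|t\Tr(F-i\eta)^{-1}-i\pi\rho_R|>C\eta\big)\to0 .
\end{equation}

Fix $z$ with $\Im z>0$. For $\zeta\in\{0,i\eta,i\infty\}$ let $\cR_\zeta=(M-z-\zeta\Pi)^{-1}$, where $\cR_{i\infty}$ means $(M_{\rm out}-z)^{-1}$ extended by zero. Put $\omega_\zeta=z+t\,\EE\Tr\cR_\zeta-b_n$. By (\ref{cond}), $\omega_0\to z+i\pi$. The matrices $\cR_\zeta$ have norm at most $1/\Im z$ and differ by rank at most $L$. So all $\omega_\zeta$ are bounded, and $\Im\omega_\zeta\ge\Im z$. Lemma 3 of the Appendix therefore applies with bounded $A$. Subtract its conclusions for $\zeta$ and for $0$, with $Q=1$, and use (\ref{cond}). Every limit point $\omega$ of $\omega_\zeta$ satisfies
\begin{equation}\label{omega}
\omega=z+i\pi+\ell(\omega+\zeta)-\ell(\omega),
\end{equation}
with $\ell(\omega+i\infty)=0$.

For $\zeta=i\infty$ this gives $\Im\omega\le\Im z+\pi$. Taking $z=i\delta$, we get for each $\delta>0$ and all large $n$
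\begin{equation}\label{out}
t\,\EE\,\#\{k:|\mu_k|\le\delta\}\le8\delta,\qquad t\,\EE\sum_{|\mu_k|>\delta}\mu_k^{-2}\le8/\delta .
\end{equation}

For $\zeta=i\eta$ we show that $\Im\omega\ge\pi/4$. Recall that $\Im\ell(w)$ is the angle under which $[-R,R]$ is seen from $w$. If $|\Re\omega|\ge R$, then $\Im\ell(\omega)\le\pi/2$. If $|\Re\omega|<R$ and $\Im\omega\le1$, then $\Im\ell(\omega+i\eta)\ge\pi/4$. In both cases (\ref{omega}) gives the bound, and in the remaining case $\Im\omega>1$. Since $\ell'$ is bounded on $\{\Im w\ge\pi/4\}$, it follows that $\omega=z+i\pi+O(\eta)$.

Now take $z=i\delta^2$ with $\delta<\eta/2$. The inner block of $\cR_{i\eta}$ is $(F(z)-i\eta)^{-1}$. By Lemma 3 with $Q=\Pi$,
\begin{equation}\label{Fz}
t\Tr(F(z)-i\eta)^{-1}=\ell(\omega_{i\eta}+i\eta)+o(1)=i\pi\rho_R+O(\eta)+o(1)
\end{equation}
in probability.

To pass from $F(z)$ to $F$, write $F(z)-F=T_1+T_2$, where $T_1$ collects the terms with $|\mu_k|\le\delta$. For the other terms $|(\mu_k-U)^{-1}-(\mu_k-z)^{-1}|\le4\delta^2/\mu_k^2$. By (\ref{out}), the rank of $T_1$ and the trace norm $\|T_2\|_1$ both have expectation at most $CL\delta$. The inverses of $F(z)-i\eta$ and $F-i\eta$ have norm at most $1/\eta$. By the resolvent identity, their traces differ by at most $2\operatorname{rank}(T_1)/\eta+2\|T_2\|_1/\eta^2$. After multiplication by $t$ this has expectation $O(\delta/\eta^2)$. Since $\delta$ is arbitrary, (\ref{Fz}) implies (\ref{dos}).

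\medskip
{\bf Step 4. The local statistics of $F$.} We have $F=K+\sqrt t\,W_{\rm in}$, where the $L\times L$ GOE matrix $W_{\rm in}$ is independent of $K$. We need a polynomial bound on $\|K\|$. The statements in this paragraph hold with probability tending to one. By (\ref{out}) and the choice of $U$, $\min_k|\mu_k-U|\ge\tau^{-4}$ and $\sum_k(\mu_k-U)^{-2}\le\tau^{19/2}$. Computing the second moment of the Hilbert--Schmidt norm, we get
\[
\Big\|t\sum_k\frac{x_kx_k^t-1}{\mu_k-U}\Big\|\le\tau^5 .
\]
So $K$ and $F$ are within $2\tau^5$ of the same scalar matrix. By (\ref{dos}) with a small $\eta$, $F$ has an eigenvalue of modulus $O(1)$. This bounds the scalar, and $\|K\|\le L^6$.

Lemma 4 of the Appendix now applies with $T=2R$ and $p=\rho_R/(2R)$. It shows that the point process $\Xi^F$ of the eigenvalues of $\tau F$ converges to $\Sine$ rescaled to density $\rho_R$. By Step 2, the same is true without conditioning on $V$.

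\medskip
{\bf Step 5. Comparison of $F$ and $M$.} Let $n_-$ count negative eigenvalues. For real $x$, the inertia formula for Schur complements gives
\[
n_-(M-U-x\Pi)=n_-(M_{\rm out}-U)+n_-(F-x).
\]
We have $M-U-x\le M-U-x\Pi$ for $x>0$, and the reverse inequality for $x<0$. Hence between $0$ and any real $x$ the matrix $M-U$ has at least as many eigenvalues as $F$.

Let $\Xi^M$ be the point process of the eigenvalues of $\tau(M-U)$. Let $N_M(y)\ge N_F(y)$ be the numbers of points of $\Xi^M$ and $\Xi^F$ between $0$ and $y$. Proposition 1, applied to $\tilde H$, gives $\EE N_M(y)\to|y|$. Step 4 and Fatou's lemma give $\liminf\EE N_F(y)\ge\rho_R|y|$. Integrating by parts, we conclude that for smooth compactly supported $\phi$
\[
\limsup_{n\to\infty}\EE\big|\Xi^M(\phi)-\Xi^F(\phi)\big|\le(1-\rho_R)\int|y\phi'(y)|\,dy .
\]
As $R\to\infty$ we have $\rho_R\to1$. Therefore $\Xi^M$ converges to $\Sine$. Since $\tau U\to0$, this proves Theorem 1.1(ii). $\Box$

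\medskip
{\bf Remark 1}

The derivatives of $f$ of order higher than one were used only in Step 1. Theorems 1.1(i) and 1.2 need (\ref{dens}) only for $j\le2$, the case $j=2$ serving only for the decay of $\chi$ at infinity.

\medskip
{\bf Remark 2}

We have not identified the limit of $\Xi_n$ when $\tau$ tends to a positive constant. The window $n^{1/\beta}\ll\lambda\le n^{1/\beta+o(1)}$ next to the bulk is not covered, and neither are rectangular matrices. As $\alpha\downarrow1$ the scale $n^{2/(1+\alpha)}$ merges with the width of the bulk, so the Cauchy law of \cite{SF} is the borderline case of our results and is not included in them.

\section{Appendix}

The first lemma is the usual derivation of the Pastur equation (see \cite{PS}), arranged so that the error does not depend on the dimension.

\begin{lemma}
Let $t>0$, and let $D$ be a complex diagonal matrix with $\Im D_{jj}\le-\eta<0$. Put $\cR=(D+\sqrt t\,W)^{-1}$, $m=t\,\EE\Tr\cR$ and $Z=(D-m)^{-1}$. Suppose that $A\ge1$ bounds both $\Im m/\eta$ and $t\Tr Z^*Z$. Then for every diagonal $Q$ with $\|Q\|\le1$,
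\[
\big\|t\Tr Q\cR-t\Tr QZ\big\|_{L^2}\le CtA^{3/2}/\eta ,
\]
where $C$ is an absolute constant.
\end{lemma}

{\bf Proof.} We have $\|\cR\|\le1/\eta$, $\|Z\|\le1/\eta$ and $t\,\EE\Tr\cR^*\cR\le\Im m/\eta\le A$. The Gaussian Poincar\'e inequality gives $\Var(t\Tr Q\cR)\le2t^2A/\eta^2$. Gaussian integration by parts in $(D+\sqrt t\,W)\cR=1$ gives
\[
(D-m)\,\EE\cR=1+\EE\big[(t\Tr\cR-m)\cR\big]+t\,\EE\cR^2 .
\]
Multiply by $tQZ$ and take the trace. By the Cauchy--Schwarz inequality, the last two terms contribute at most $\sqrt2\,tA^{3/2}/\eta$ and $tA/\eta$. $\Box$

\medskip
For an $L\times L$ symmetric matrix $V$ write $m_V(z)=L^{-1}\Tr(V-z)^{-1}$. We use the following special case of \cite[Theorem 2.2]{LSY}.

\medskip
{\it Let $V=V_L$ be deterministic real symmetric matrices such that $\|V\|\le L^C$ and
\[
c\le\Im m_V(E+i\eta)\le C\qquad\text{for }|E|\le L^{-1/100},\quad L^{-1/10}\le\eta\le10 .
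\]
Put $t'=L^{-1/20}$. Let $m_*$ be the solution of $m_*(z)=m_V(z+t'm_*(z))$ with $\Im m_*>0$, and let $\rho=\Im m_*(i0)/\pi$. Multiply the eigenvalues of $V+\sqrt{t'/L}\,W$ by $L\rho$. Then all their correlation functions converge weakly to those of $\Sine$.}

\medskip
The point processes converge as well, since $\Sine$ is determined by its correlation functions.

\begin{lemma}
Let $F=K+\sqrt{T_L/L}\,W$ be an $L\times L$ matrix, where $T_L\to T>0$ and $K$ is real symmetric and independent of $W$. Suppose that $\PP(\|K\|\le L^6)\to1$. Suppose also that for some $p,C>0$ and every $\eta\in(0,1]$
\[
\PP\big(|m_F(i\eta)-i\pi p|>C\eta\big)\to0 .
\]
Then the point process of the eigenvalues of $LpF$ converges to $\Sine$.
\end{lemma}

{\bf Proof.} By passing to subsequences and conditioning, we may assume that $K$ is deterministic and diagonal, that the hypothesis holds for rational $\eta$, and that $m_K$ converges locally uniformly in the upper half-plane. Put $T'=T_L-t'$. With independent GOE matrices $W'$ and $W''$, write
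\[
F=V+\sqrt{t'/L}\,W'',\qquad V=K+\sqrt{T'/L}\,W' .
\]
Since $\|F-V\|\to0$ in probability, $\limsup|\EE m_V(i\eta)-i\pi p|\le C\eta$.

Let $\omega_L(z)=z+T'\EE m_V(z)$ and $\Psi_L(\omega)=\omega-T'm_K(\omega)$. For $L^{-1/10}\le\Im z\le1$, Lemma 3 with $A=C(\Im z)^{-2}$ gives
\begin{equation}\label{sub}
\Psi_L(\omega_L(z))=z+O(L^{-3/5}),\qquad \Var m_V(z)=O(L^{-6/5}).
\end{equation}
The limit $\Psi$ of $\Psi_L$ is analytic and not constant. Taking $z=i\eta$ and letting $\eta\to0$ after $L\to\infty$, we see that $\Psi$ vanishes at $\omega_*=i\pi pT$.

For every small $r>0$ there is $c_r>0$ such that $|\Psi|\ge c_r$ on the circle $|\omega-\omega_*|=r$. Choose a rational $\eta_0<c_r/2$ so small that $\omega_L(i\eta_0)$ lies inside this circle for large $L$. By (\ref{sub}), $\omega_L(z)$ cannot reach the circle while $z$ stays in the connected set
\[
\Omega=\{z:\ |z|\le\eta_0,\ \Im z\ge L^{-1/10}\}.
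\]
On $\Omega$ the function $m_V$ has Lipschitz constant at most $L^{1/5}$. Apply the variance bound in (\ref{sub}) on a grid of mesh $L^{-1/4}$. We conclude that for each small $\delta>0$ there is $\eta_0>0$ such that, with probability tending to one, $|m_V-i\pi p|\le\delta$ on $\Omega$.

Since $\eta\Im m_V(E+i\eta)$ increases in $\eta$ and is at most $1$, the conditions of the theorem quoted above hold for $V$ with probability tending to one. It remains to identify $\rho$. If $0<y\le\eta_0/2$ and $|m_*(iy)-i\pi p|\le2\delta$, then $iy+t'm_*(iy)\in\Omega$, and so $|m_*(iy)-i\pi p|\le\delta$. The last bound holds at $y=\eta_0/2$, because there $|m_*|\le2/\eta_0$. By continuity it holds down to $y=0$. Thus $\rho\to p$ in probability, and the lemma follows. $\Box$

\end{document}
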